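\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}
\newcommand{\Vh}{\mathcal V^{\mathrm{high}}}
\newcommand{\Fo}{F^{\mathrm{out}}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\Draw}{\mathsf{Draw}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Update}{\mathsf{Update}}
\DeclareMathOperator{\vbl}{vbl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\poly}{poly}
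\DeclareMathOperator{\Law}{Law}

\title{A Short Proof of Fast Almost-Uniform Sampling for Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of generating a nearly uniform solution of a random $k$-SAT formula with $n$ variables and density $\alpha$. For $k\ge2^{20}$ and $\alpha\le 2^k/k^{16}$, He, Li, and Yang reach any inverse-polynomial accuracy in expected time $\widetilde O(\poly(k,\alpha+1)\,n^{2+\eta})$, where $\eta\le2^{16-k}$. We give a short proof of a stronger statement. If $k^2(1+\alpha)\le2^{k-20}$, then with high probability over the formula one can sample within total variation distance $2^{-n^{1/4}}$ in expected time
\[
 \widetilde O\bigl(k^3(1+\alpha)^2\,n^{1+\gamma}\bigr),\qquad \gamma=k2^{16-k}.
\]

The sampler inserts the clauses one at a time. It repairs a violated clause by redrawing a small block of variables, and then recursively inserts and deletes clauses on the boundary of that block. High-degree variables are absorbed into the blocks, so they need no separate dynamics. The proof uses two union bounds, the Lov\'asz local lemma, and an identity for Catalan numbers. It needs no cluster expansion, inclusion--exclusion, or mixing-time estimate.
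\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A random $k$-SAT formula $\Phi=\Phi(k,n,m)$ has $n$ Boolean variables and $m=\lfloor\alpha n\rfloor$ independent clauses of $k$ random literals. For large $k$, solutions exist up to a threshold density $2^k\ln2-O(1)$~\cite{DSS22}, and one of them can be found efficiently up to density $(1-o_k(1))2^k\ln k/k$~\cite{Coj10}. The sampling problem is more demanding: the law of the output must be close to the uniform distribution $\mu_\Phi$ on all solutions.

Montanari and Shah~\cite{MS07} approximated the log-partition function of a soft version of the model at densities of order $\ln k/k$. Galanis, Goldberg, Guo, and Yang~\cite{GGGY21} counted solutions at densities exponential in $k$, by setting aside the variables of high degree. Samplers running in almost linear time followed, up to density $2^{0.039k}$~\cite{CGG24} and $2^{k/3}/\poly(k)$~\cite{HWY23}. Chen, Lonkar, Wang, Yang, and Yin~\cite{CLWYY25} then reached $2^k/\poly(k)$, with time $(n/\eps)^{\poly(k,\alpha)}$ for accuracy $\eps$. For worst-case instances with violation probability $p$ and dependency degree $D$, sampling is now possible when $pD^2$ is a small constant~\cite{LWYZZ26,JMP26,Ach26}. For a random formula this condition already fails near density $2^{k/2}$.

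He, Li, and Yang~\cite{HLY26} obtained a universal exponent at density $2^k/k^{16}$, and theirs is the only earlier proof of such a bound that we know. It has two layers. A heat-bath chain samples a high-degree core, and its spectral gap is bounded through a polymer expansion, a component-swap comparison, and an exploration martingale. The other variables are sampled by a variant of the algorithm of~\cite{LWYZZ26}, which realizes a signed inclusion--exclusion formula through a parity pairing. This leads to the following question.
\begin{quote}
\itshape Can one elementary recursion handle both the high-degree variables and the rest of the formula?
\end{quote}

\subsection{Our result}

We show that it can. The model is that of~\cite{HLY26}: the $km$ literals are independent and uniform among the $2n$ possibilities, so repeated variables and tautologies may occur.

\begin{theorem}\label{thm:main}
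Fix a positive integer $k$ and a real $\alpha>0$ with
\begin{equation}\label{eq:density}
 k^2(1+\alpha)\le2^{k-20},
\end{equation}
and put $\gamma=k2^{16-k}$. There is a randomized algorithm with the following property. For all $n$ above a threshold depending on $k$ and $\alpha$, with probability $1-o(1)$ over $\Phi$, the algorithm halts almost surely on input $\Phi$ and outputs a satisfying assignment $X$ with
\[
 \dTV(\Law(X),\mu_\Phi)\le2^{-n^{1/4}}.
\]
Its expected running time is $\widetilde O(k^3(1+\alpha)^2n^{1+\gamma})$, where $\widetilde O$ hides an absolute constant and a fixed power of $\log n$.
\end{theorem}

Condition~\eqref{eq:density} forces $k\ge30$, so $\gamma<0.002$. The main theorem of~\cite{HLY26} is a special case.

\begin{corollary}[{\cite[Theorem 1.1]{HLY26}}]\label{cor:HLY}
Fix $k\ge2^{20}$, $0<\alpha\le2^k/k^{16}$, and $B>0$. For large $n$, with high probability over $\Phi$, and simultaneously for all $n^{-B}\le\eps\le1/2$, the algorithm halts almost surely and outputs a satisfying assignment whose law is within total variation distance $\eps$ of $\mu_\Phi$. Its expected time is $\widetilde O(\poly(k,\alpha+1)n^{2+\eta})$, with $\eta=2^{16-k}$ and a polynomial of universal degree.
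\end{corollary}
\begin{proof}
Here $k^2(1+\alpha)\le2^{k+1}/k^{14}\le2^{k-20}$ and $1+\gamma<2$. For large $n$ we have $2^{-n^{1/4}}\le n^{-B}$, so the algorithm can ignore $\eps$.
\end{proof}

\subsection{Technique overview}

We keep a uniform solution $X$ of a subformula and add clauses to it one by one.

\subsubsection*{Repair by blocks.}
Suppose that $X$ violates the new clause $c$. We draw new values for a block $S$ of variables around $c$, from their correct marginal law. Outside $S$, the old and new values induce two formulas that differ only in clauses on the boundary of $S$. We pass from one to the other by inserting and deleting these clauses recursively.

The block is chosen so that every boundary clause has all but at most three of its variables outside the blocks and of low degree. By the local lemma, such a clause is violated with probability at most $\rho=2^{7-k}$. An insertion or deletion therefore triggers further work with probability $O(\rho)$, whereas a typical block has $O(k^2(1+\alpha))$ boundary clauses. Under~\eqref{eq:density} the recursion is subcritical.

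\subsubsection*{Testing a clause.}
The new values on $S$ come from rejection sampling, in which each boundary clause is tested by a coin that shows its violation probability $r\le\rho$. This coin must usually be tossed without any recursion. Running the same rejection sampler on the block of that clause, with violating proposals boosted, gives a bit whose odds are $r/(2\rho)$. A random walk turns these odds into a coin of bias $r/(6\rho)$, and we toss this coin only with probability $6\rho$.

\subsubsection*{High-degree variables.}
A block of large total degree $D$ only slows the rejection sampler, by a factor $e^{O(\rho D)}$. Along a branch of the recursion of depth $d$, these factors multiply to at most $2^dn^\gamma$, and subcriticality supplies a factor $4^{-d}$. This one estimate replaces the core dynamics of~\cite{HLY26}.

\subsubsection*{Sources of the ideas.}
Updating a sample after one new constraint, by pinning variables and recursing on the clauses that differ, is due to Wang and Yin~\cite{WY24}, and was applied to random formulas in~\cite{CLWYY25}. Those works compute the required probabilities by linear programming. Mutually recursive insertion and deletion appear in~\cite{LWYZZ26}. Recursing only with small probability comes from Anand and Jerrum~\cite{AJ22}, and was combined with Bernoulli factories in~\cite{HWY22,HWY23}. The closure of the high-degree variables goes back to~\cite{GGGY21}. Our structural lemmas are variants of those in~\cite[Section~3]{HLY26}, and the clause-by-clause rejection test for a block is the one in their core update. The boosted sampler is a Bernoulli race~\cite{DHKN21}. What we add is to enlarge the closure as variables are pinned, so that the block sampler can produce its own coins.

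\subsection{Organization}
Section~\ref{sec:prelim} states the local lemma and the coin identity. Section~\ref{sec:structure} constructs the blocks and bounds their degrees. Section~\ref{sec:recursion} defines the recursion and proves it correct. Section~\ref{sec:full} bounds its cost and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Let $\V$ be the set of variables and $\C$ the set of labeled clauses. For a clause or a set of clauses $T$, let $\vbl(T)$ be the set of variables occurring in it. A clause \emph{meets} $A\subseteq\V$ if it contains a variable of $A$. We write $\deg(A)$ for the number of literal occurrences whose variable lies in $A$, so at most $\deg(A)$ clauses meet $A$. Two clauses are adjacent if they share a variable. Connectivity and components of clause sets always refer to this adjacency in the original formula $\Phi$. When we count the variables of a clause, we count distinct ones.

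\subsection{Lov\'asz local lemma}
We use the symmetric local lemma together with its conditional bound.

\begin{theorem}[{\cite{EL75}, \cite[Theorem 2.1]{HSS11}}]\label{thm:LLL}
Let $B,B_1,\dots,B_t$ be events of probability at most $p$, each determined by a set of independent variables. Suppose that each event shares variables with at most $D$ of the other events $B_i$, and that $p\le x(1-x)^D$ for some $x\in(0,1)$. Then with positive probability no $B_i$ occurs, and $\Pr[B\mid\text{no $B_i$ occurs}]\le x$.
\end{theorem}

\subsection{A Bernoulli factory for odds}
General factories~\cite{NP05,Hub16} could be used here. We give a direct one, based on path counting as in~\cite{GMS46}.

\begin{lemma}\label{lem:odds}
Draw independent bits, each equal to $1$ with probability $y\le1/3$, until the zeros outnumber the ones. Let $h$ be the number of ones drawn. The expected number of draws is at most $3$, and
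\[
 \E\Bigl[\frac h{h+2}\Bigr]=\frac13\cdot\frac y{1-y}.
\]
\end{lemma}
\begin{proof}
The excess of zeros over ones has drift $1-2y\ge1/3$ and is stopped on reaching $1$. Wald's identity, applied to the truncated stopping times, bounds the expected number of draws by $3$.

The case $y=0$ is trivial, so let $y>0$. With $C_j=\frac1{j+1}\binom{2j}j$ the $j$th Catalan number, $\Pr[h=j]=C_jy^j(1-y)^{j+1}$. Shifting the index gives
\[
 \E\Bigl[\frac{C_{h+1}}{C_h}\Bigr]=\sum_{j\ge0}C_{j+1}y^j(1-y)^{j+1}
 =\frac{\Pr[h\ge1]}{y(1-y)}=\frac1{1-y}.
\]
The lemma follows because $C_{h+1}/C_h=1+3h/(h+2)$.
\end{proof}

\section{Structural Properties of Random SAT Formulae}\label{sec:structure}

Assume~\eqref{eq:density} from now on, and set
\[
 \lambda=1+m/n,\qquad \Delta=6k\lambda,\qquad \rho=2^{7-k},\qquad
 \ell=\log_2n,\qquad L=\lceil n^{1/3}\rceil.
\]
Here $\Delta$ is the threshold for high degree, $\rho$ will bound violation probabilities, and $L$ limits the depth of the recursion. By~\eqref{eq:density},
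\begin{equation}\label{eq:small}
 \rho k\Delta=768\,k^2\lambda2^{-k}<10^{-3}.
\end{equation}

\subsection{Expansion and degree estimates}
Only two properties of the random formula are needed.

\begin{condition}[Nice formula]\label{cond:nice}
We call $\Phi$ \emph{nice} if $1+k(4L+\ell)\le\sqrt n$ and the following hold.
\begin{itemize}
\item \textbf{Expansion.} Every set $T$ of at most $\sqrt n$ clauses satisfies
\begin{equation}\label{eq:expansion}
 |\vbl(T)|\ge(k-2)|T|.
\end{equation}
\item \textbf{Degrees.} Every connected clause set $T$ and every $A\subseteq\vbl(T)$ satisfy
\begin{equation}\label{eq:degree}
 \deg(A)\le\tfrac\Delta2\bigl(|A|+|T|\bigr)+2\ell.
\end{equation}
\end{itemize}
\end{condition}

\begin{lemma}\label{lem:nice}
The random formula $\Phi$ is nice with probability $1-o(1)$.
\end{lemma}
\begin{proof}
The first inequality holds for large $n$. For expansion, reveal the $kt$ occurrences of $t$ given clauses in order. Each repeats an earlier variable with conditional probability at most $kt/n$, and a failure of~\eqref{eq:expansion} needs at least $2t$ repeats. So the failure probability is at most
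\[
 \sum_{1\le t\le\sqrt n}\binom mt\binom{kt}{2t}\Bigl(\frac{kt}n\Bigr)^{2t}
 \le\sum_{1\le t\le\sqrt n}\Bigl(\frac{e^3\lambda k^4t}{4n}\Bigr)^t
 \le\sum_{t\ge1}\Bigl(\frac{6\lambda k^4}{\sqrt n}\Bigr)^t=o(1).
\]

For degrees, note that a fresh clause is adjacent to a given one with probability at most $k^2/n$. By a union bound over spanning trees, the expected number of connected sets of $t$ clauses is at most
\[
 \binom mt\,t^{t-2}\Bigl(\frac{k^2}n\Bigr)^{t-1}\le n(ek^2\lambda)^t\le n2^{(k-1)t}.
\]
Condition on the clauses of such a set $T$, and fix one of the at most $2^{kt}$ sets $A\subseteq\vbl(T)$. The number $N$ of occurrences of $A$ in the other clauses is binomial, with
\[
 \E\,2^N\le(1+|A|/n)^{km}\le2^{2k\lambda|A|}.
\]
By Markov's inequality, $N>2k\lambda|A|+2kt+2\ell$ has probability at most $2^{-2kt}n^{-2}$. Summing over $A$, $T$, and $t$ gives at most $\sum_{t\ge1}2^{-t}/n=1/n$. Outside this event, $\deg(A)\le N+kt$ implies~\eqref{eq:degree}.
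\end{proof}

For the rest of the paper, $\Phi$ is a fixed nice formula.

\subsection{High-degree separation}
Let $\Vh=\{v\in\V:\deg(v)\ge\Delta\}$. Given a clause set $P$, start with $M=P$ and repeatedly add to $M$ a clause that has at least four variables in $\Vh\cup\vbl(M)$. The final set is the \emph{closure} $\cl(P)$. It is the smallest superset of $P$ to which nothing can be added, so it does not depend on the order of the additions and it grows with $P$. Put $W_P=\Vh\cup\vbl(\cl(P))$. By construction,
\begin{equation}\label{eq:closed}
 \text{every clause outside $\cl(P)$ has at most three variables in $W_P$.}
\end{equation}

\begin{lemma}\label{lem:closure}
If $|P|=d\le L$, then every component $T$ of $\cl(P)$ satisfies
\[
 |T|\le4d+4\ell/\Delta\le\sqrt n\qquad\text{and}\qquad\deg(\vbl(T))\le3k(\Delta d+\ell).
\]
\end{lemma}
\begin{proof}
We show that the size bound holds for the components of $M$ throughout the process. It holds for $M=P$. A new clause joins at most $k$ existing components, so the component $T$ that it creates has $|T|\le1+k(4L+\ell)\le\sqrt n$. Thus~\eqref{eq:expansion} applies to $T$.

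Let $A=\Vh\cap\vbl(T)$. Since $\deg(A)\ge\Delta|A|$, inequality~\eqref{eq:degree} gives $|A|\le|T|+4\ell/\Delta$. List the clauses of $T$ in the order in which they entered $M$. Each clause of $T\setminus P$ has four variables that lie in $A$ or in earlier clauses of $T$. It therefore contributes at most $k-4$ new variables outside $A$, and
\[
 (k-2)|T|\le|\vbl(T)|\le|A|+(k-4)|T|+4d\le(k-3)|T|+4d+4\ell/\Delta.
\]
This is the size bound. Finally, \eqref{eq:degree} applied to the whole of $\vbl(T)$ gives
\[
 \deg(\vbl(T))\le\tfrac\Delta2(k+1)|T|+2\ell\le2(k+1)\Delta d+(2k+4)\ell\le3k(\Delta d+\ell).\qedhere
\]
\end{proof}

\subsection{Blocks and residual formulas}
A path records the clauses met along one branch of the recursion.

\begin{definition}[Paths and blocks]\label{def:path}
The empty sequence is a \emph{path}, with $T_\emptyset=U_\emptyset=\emptyset$ and $\partial\emptyset=\C$. If $P$ is a path and $c\in\partial P$, then the sequence $Q=Pc$ is a path. Viewing $Q$ also as a set of clauses, define
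\begin{itemize}
\item $T_Q$, the component of $\cl(Q)$ that contains $c$;
\item the \emph{pinned set} $U_Q=\vbl(T_Q)$;
\item the \emph{block} $S_Q=U_Q\setminus U_P$ and its degree $D_Q=\deg(S_Q)$;
\item the \emph{boundary} $\partial Q$, consisting of the clauses outside $T_Q$ that meet $S_Q$.
\end{itemize}
\end{definition}

If $P\ne\emptyset$, then $c$ meets $U_P$. Hence $T_P\subseteq T_Q$ and $U_P\subseteq U_Q$ in all cases. As $T_P$ is a component of $\cl(P)$, a clause outside $T_P$ that meets $U_P$ is outside $\cl(P)$. By~\eqref{eq:closed},
\begin{equation}\label{eq:three}
 \text{every clause outside $T_P$ has at most three variables in $U_P$.}
\end{equation}
Every clause has at least $k-2$ variables by~\eqref{eq:expansion}. So all clauses of $T_Q\setminus T_P$ meet $S_Q$, and
\begin{equation}\label{eq:count}
 |T_Q\setminus T_P|+|\partial Q|\le D_Q.
\end{equation}

For $F\subseteq\C\setminus T_P$, the \emph{residual formula} $\Phi_P[F]$ has variables $\V\setminus U_P$. Its clauses are those of $F$, with all literals on $U_P$ erased. Let $Z_{P,F}$ be its number of solutions and $\mu_{P,F}$ their uniform law. In particular, $\mu_{\emptyset,\C}=\mu_\Phi$. For an assignment to unpinned variables, ``satisfies'' and ``violates'' refer to the shortened clauses.

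\begin{lemma}\label{lem:marginal}
Let $P$ be a path of length at most $L$, and let $F\subseteq\C\setminus T_P$.
\begin{enumerate}
\item[(i)] If every component of $F$ has at most $\sqrt n$ clauses, then a uniform assignment satisfies $\Phi_P[F]$ with probability at least $(1-\rho)^{|F|}$.
\item[(ii)] We have $Z_{P,F}>0$. If $P\ne\emptyset$ and $c\in\partial P$, then $\mu_{P,F}(c\text{ is violated})\le\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take a component $T$ of $F$. By~\eqref{eq:expansion}, at least $2|\vbl(T)|-k|T|\ge(k-4)|T|$ variables occur in exactly one clause of $T$. So some clause has $k-4$ variables that occur in no other clause of $F$, and by~\eqref{eq:three} at least $k-7$ of them are unpinned. Given all remaining variables, this clause is violated with probability at most $2^{7-k}=\rho$. Remove it and induct on $|F|$.

(ii) By (i) and Lemma~\ref{lem:closure}, some assignment $\omega$ to $W_P\setminus U_P$ satisfies $F\cap\cl(P)$. Fix any such $\omega$. By~\eqref{eq:closed}, every clause outside $\cl(P)$ has at least $k-5$ variables outside $W_P$, all of degree less than $\Delta$. Given $\omega$, it is violated with probability at most $\rho/4$, and it shares unassigned variables with at most $k\Delta$ clauses. Since $(1-\rho)^{k\Delta}\ge1/4$ by~\eqref{eq:small}, Theorem~\ref{thm:LLL} applies to $F\setminus\cl(P)$ with $x=\rho$. Thus $\omega$ extends to a solution. If $P\ne\emptyset$ and $c\in\partial P$, then $c\notin\cl(P)$, so a uniform extension violates $c$ with probability at most $\rho$. Now average over $\omega$.
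\end{proof}

Pinning one more block produces another residual formula. Let $Q=Pc$ have length at most $L$, and let $\sigma\in\{0,1\}^{S_Q}$. Write $\Fo$ for the clauses of $F$ that do not meet $S_Q$, and $F^\sigma$ for the clauses of $F\setminus T_Q$ in which $\sigma$ makes no literal true. Then $\Fo\subseteq F^\sigma\subseteq\Fo\cup\partial Q$. Since $c\in T_Q$, the set $F^\sigma$ does not depend on whether $c\in F$.

A pair $(\sigma,Y)$ solves $\Phi_P[F]$ exactly when $\sigma$ satisfies $F\cap T_Q$ and $Y$ solves $\Phi_Q[F^\sigma]$. Writing $\mu_{P,F}(\sigma)$ for the marginal on $S_Q$, we obtain
\begin{equation}\label{eq:split}
 \mu_{P,F}(\sigma)=\one[\sigma\text{ satisfies }F\cap T_Q]\,\frac{Z_{Q,F^\sigma}}{Z_{P,F}},
 \qquad
 \mu_{P,F}(\,\cdot\mid\sigma)=\mu_{Q,F^\sigma},
\end{equation}
where the second identity holds whenever $\mu_{P,F}(\sigma)>0$.

\section{Recursive Sampler for the Residual Formulas}\label{sec:recursion}

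\subsection{The three procedures}
Each procedure takes a path $P$, a set $F\subseteq\C\setminus T_P$, and a clause $c\in\partial P$. We write $Q=Pc$ and $S=S_Q$, and all random choices are fresh. The procedure $\Draw$ samples the block, $\Test$ tosses the violation coin of $c$, and $\Update$ inserts or deletes $c$. Their work is divided into \emph{rounds at $Q$}.

\begin{definition}[Block sampler]
Let $q$ be the fraction of $\{0,1\}^S$ that violates $c$, and put $w=q/(2\rho)$. The procedure $\Draw(P,F,c)$ repeats the following round until a round is not rejected.
\begin{enumerate}
\item With probability $1/(1+w)$, set $i=0$ and choose $\sigma\in\{0,1\}^S$ uniformly. Otherwise set $i=1$ and choose $\sigma$ uniformly among the assignments to $S$ that violate $c$.
\item Reject if $\sigma$ violates a clause of $F\cap T_Q$.
\item List $F^\sigma\setminus\Fo$ as $b_1,\dots,b_t$, and put $G_j=\Fo\cup\{b_1,\dots,b_j\}$. For $j=1,\dots,t$, call $\Test(Q,G_{j-1},b_j)$, and reject unless it returns $\bot$.
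\item Return $(i,\sigma)$. We call $i$ the \emph{label} of $\sigma$.
\end{enumerate}
\end{definition}

By~\eqref{eq:three}, $c$ has at least $k-5$ variables in $S$, so $q\le\rho/4$ and $w\le1/8$.

\begin{definition}[Violation test]
For $P\ne\emptyset$ and $c\notin F$, the procedure $\Test(P,F,c)$ is as follows.
\begin{enumerate}
\item With probability $1-6\rho$, return $\bot$.
\item Call $\Draw(P,F,c)$ until label $0$ has appeared more often than label $1$. Let $h$ be the number of outputs with label $1$.
\item With probability $h/(h+2)$, return the first assignment with label $1$. Otherwise return $\bot$.
\end{enumerate}
\end{definition}

\begin{definition}[Insertion and deletion]
The procedure $\Update(P,F,c;X)$ also takes a solution $X$ of $\Phi_P[F]$. If $P=\emptyset$, we require $c\notin F$.
\begin{enumerate}
\item \emph{Insertion ($c\notin F$).} If $X$ satisfies $c$, return $X$. Otherwise let $\tau$ be the assignment returned by $\Draw(P,F\cup\{c\},c)$.

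\noindent\emph{Deletion ($c\in F$).} Let $\tau=\Test(P,F\setminus\{c\},c)$. If $\tau=\bot$, return $X$.
\item Write $X=(\sigma,Y)$ with $\sigma\in\{0,1\}^S$, and set $G=F^\sigma$. For each $b\in F^\sigma\triangle F^\tau$ in turn, set $Y\gets\Update(Q,G,b;Y)$ and then $G\gets G\triangle\{b\}$. This whole step counts as one round.
\item Return $(\tau,Y)$.
\end{enumerate}
\end{definition}

\subsection{Correctness and the number of rounds}
We analyze an \emph{ideal execution}, in which calls to $\Test$ and $\Update$ with $|P|=L$ are answered by an oracle. The oracle returns a fresh sample from the law stated in (b) or (c) below, which exists by Lemma~\ref{lem:marginal}. The actual algorithm will restart before it needs the oracle.

\begin{proposition}\label{prop:correct}
Let $|P|<L$, and put $\mu=\mu_{P,F}$ and $K=e^{2\rho D_Q}$. In the ideal execution the three procedures halt almost surely and satisfy the following.
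\begin{enumerate}
\item[(a)] $\Draw(P,F,c)$ returns $(0,\sigma)$ and $(1,\sigma)$ with probabilities proportional to
\[
 \mu(\sigma)\qquad\text{and}\qquad\frac{\mu(\sigma)\,\one[\sigma\text{ violates }c]}{2\rho},
\]
respectively. It performs at most $9K/8$ rounds at $Q$ in expectation.
\item[(b)] $\Test(P,F,c)$ returns each $\sigma$ that violates $c$ with probability $\mu(\sigma)$, and otherwise returns $\bot$. It performs at most $21\rho K$ rounds at $Q$ in expectation.
\item[(c)] If $X\sim\mu$, then $\Update(P,F,c;X)$ has law $\mu_{P,F\triangle\{c\}}$. It performs at most $22\rho K$ rounds at $Q$ in expectation if $P\ne\emptyset$, and at most $3K$ if $P=\emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use downward induction on $|P|$. The calls with first argument $Q$ halt and have the stated laws, either by induction or by the definition of the oracle.

(a) The $j$th test in step~3 returns $\bot$ with probability
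\[
 1-\mu_{Q,G_{j-1}}(b_j\text{ is violated})=Z_{Q,G_j}/Z_{Q,G_{j-1}}.
\]
These ratios telescope, so $\sigma$ passes steps 2 and 3 with probability
\[
 \one[\sigma\text{ satisfies }F\cap T_Q]\;Z_{Q,F^\sigma}/Z_{Q,\Fo}.
\]
By~\eqref{eq:split}, this is proportional to $\mu(\sigma)$. Step~1 proposes $(0,\sigma)$ with probability $2^{-|S|}/(1+w)$. If $\sigma$ violates $c$, it proposes $(1,\sigma)$ with $w/q=1/(2\rho)$ times that probability. This gives the output law.

By Lemmas~\ref{lem:closure} and~\ref{lem:marginal}(i), a uniform $\sigma$ passes step~2 with probability at least $(1-\rho)^{|T_Q\setminus T_P|}$. By Lemma~\ref{lem:marginal}(ii), it then passes step~3 with probability at least $(1-\rho)^{|\partial Q|}$. By~\eqref{eq:count}, each round succeeds with probability at least $(1-\rho)^{D_Q}/(1+w)\ge8/(9K)$.

(b) Let $r=\mu(c\text{ is violated})$, so $r\le\rho$ by Lemma~\ref{lem:marginal}(ii). By (a), a label equals $1$ with a probability $y$ satisfying $y/(1-y)=r/(2\rho)\le1/2$. Thus $y\le1/3$, and by Lemma~\ref{lem:odds} the test returns an assignment with probability
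\[
 6\rho\cdot\frac13\cdot\frac r{2\rho}=r.
\]
Given all the labels, an assignment with label $1$ follows the marginal of $\mu(\,\cdot\mid c\text{ is violated})$ on $S$. This gives the output law. By Wald's identity, the expected number of rounds is at most $6\rho\cdot3\cdot9K/8\le21\rho K$.

(c) Let $\mu'=\mu_{P,F\triangle\{c\}}$ be the target law. Condition on reaching step~2, and on the values of $\sigma$ and $\tau$. As $\tau$ was drawn with fresh randomness, \eqref{eq:split} shows that $Y\sim\mu_{Q,F^\sigma}$ at the start of the step. Under this conditioning the sequence of sets $G$ is fixed. By induction each recursive call receives an input of law $\mu_{Q,G}$, and the final $Y$ has law $\mu_{Q,F^\tau}=\mu'(\,\cdot\mid\tau)$.

Consider an insertion. Given that $X$ satisfies $c$, its law is $\mu'$. Otherwise, by (a), $\tau$ follows the marginal of $\mu'$ on $S$, so $(\tau,Y)\sim\mu'$ as well. The second case has probability at most $\rho$ if $P\ne\emptyset$, and it takes at most $9K/8+1\le3K$ rounds in expectation.

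Consider a deletion, and let $r=\mu'(c\text{ is violated})\le\rho$. By (b), with probability $1-r$ we return $X$, whose law is $\mu'(\,\cdot\mid c\text{ is satisfied})$. With probability $r$ we return $(\tau,Y)$, whose law is $\mu'(\,\cdot\mid c\text{ is violated})$. The mixture is $\mu'$. The expected number of rounds is at most $21\rho K+\rho\le22\rho K$.
\end{proof}

\section{Putting All Together: The Complete Sampler}\label{sec:full}

\subsection{Design and analysis of the full sampler}

\begin{definition}[Main sampler]
Order the clauses as $c_1,\dots,c_m$. An \emph{attempt} draws $X\in\{0,1\}^\V$ uniformly, sets
\[
 X\gets\Update(\emptyset,\{c_1,\dots,c_{j-1}\},c_j;X)\qquad\text{for }j=1,\dots,m,
\]
and outputs $X$. If a round at a path of length $L$ is about to begin, the sampler abandons the attempt and starts an independent one.
\end{definition}

The \emph{ideal attempt} is never abandoned and uses the oracle instead. By Proposition~\ref{prop:correct}(c), its output has law exactly $\mu_\Phi$. The next lemma controls both the error and the running time.

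\begin{lemma}\label{lem:rounds}
For $1\le d\le L$, let $R_d$ be the expected number of rounds that the ideal attempt performs at paths of length $d$. Then $R_d\le12\,m\,n^\gamma2^{-d}$.
\end{lemma}
\begin{proof}
Fix a path $Q$ of length $d$, with prefixes $Q_1,\dots,Q_d$, and let $R(Q)$ be the expected number of rounds at $Q$. The blocks $S_{Q_i}$ partition $U_Q$, so their degrees sum to $\deg(U_Q)$.

The main loop makes one call for each clause. A round at $Q_i$ makes at most one call to $\Test$ or $\Update$ for each clause of $\partial Q_i$, where the test inside a deletion is regarded as part of that deletion. The bounds of Proposition~\ref{prop:correct} apply to all these calls. For $\Test$ this is because its randomness is fresh. For $\Update$, the proof of (c) shows that the input has the required law given the pairs $(\sigma,\tau)$ of the enclosing calls, and these pairs determine whether the call is made and with which clause set. Hence
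\[
 R(Q_1)\le3e^{2\rho D_{Q_1}}\qquad\text{and}\qquad R(Q_{i+1})\le22\rho\,e^{2\rho D_{Q_{i+1}}}R(Q_i).
\]
For $i<d$, inequality~\eqref{eq:count} and $u\le e^u$ give $22\rho\,|\partial Q_i|\le\frac14e^{88\rho D_{Q_i}}$. Therefore
\[
 R(Q)\le3(22\rho)^{d-1}e^{2\rho\deg(U_Q)}
 \le3\cdot4^{1-d}\,e^{90\rho\deg(U_Q)}\prod_{i=1}^{d-1}\frac1{|\partial Q_i|}.
\]
By Lemma~\ref{lem:closure}, \eqref{eq:small}, and $270\rho/\ln2\le2^{16-k}$,
\[
 e^{90\rho\deg(U_Q)}\le e^{270\rho k\Delta d}\,e^{270\rho k\ell}\le2^dn^\gamma.
\]
Finally, $m^{-1}\prod_{i<d}|\partial Q_i|^{-1}$ is the probability of producing $Q$ when each successive clause is chosen uniformly from the current boundary. These probabilities sum to at most $1$ over the paths of length $d$, and the lemma follows.
\end{proof}

\subsection{Implementation and proof of the main theorem}

\begin{lemma}\label{lem:cost}
One attempt has expected running time $\widetilde O(k^3\lambda^2n^{1+\gamma})$.
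\end{lemma}
\begin{proof}
Build the incidence lists, compute $\Vh$ and $\cl(\emptyset)$, and store for each clause its number of variables in $W_\emptyset$. Together with the violation checks of the main loop, this takes $\widetilde O(n+km)$ time. The assignment is modified in place. The current closure, pinned set, and clause set are kept in global arrays, and a call undoes its changes to them when it returns.

A call computes its block only when it is about to perform a round. To do so, it adds $c$ to $\cl(P)$ and continues the closure process, scanning the incidence list of each newly covered variable. Every further clause added contains a newly covered variable. By induction, all new clauses are therefore connected to $c$ and lie in $T_Q$. A graph search from $c$ then finds $T_Q$, $S_Q$, and $\partial Q$. This takes $\widetilde O(k\deg(U_Q))$ time, which we charge to the first round of the call.

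Apart from recursion, a round touches only $S_Q$ and the clauses meeting it. We also charge to the round the initial coin or violation check of each of its at most $D_Q$ calls. The coins of bias $6\rho$ and $1/(1+w)$ have $O(k)$-bit rational parameters and are generated exactly from $O(k)$ fair bits in expectation. The coin of bias $h/(h+2)$ is charged to the more than $h$ rounds that precede it.

By Lemma~\ref{lem:closure}, a round at a path of length $d$ is thus charged $\widetilde O(k^2(\Delta d+\ell))=\widetilde O(k^3\lambda d)$ in expectation. An actual attempt is an initial segment of an ideal one. By Lemma~\ref{lem:rounds}, its expected time is
\[
 \widetilde O\Bigl(n+km+k^3\lambda\sum_{d=1}^LdR_d\Bigr)=\widetilde O(n+k^3\lambda\,m\,n^\gamma),
\]
and $m\le\lambda n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:nice}, we may assume that $\Phi$ is nice. Let $\delta$ be the probability that the ideal attempt performs a round at a path of length $L$. By Lemma~\ref{lem:rounds}, for large $n$,
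\[
 \delta\le R_L\le12\,m\,n^\gamma2^{-L}\le2^{-n^{1/4}}.
\]
An actual attempt coincides with the ideal one unless this event occurs. So the sampler halts almost surely, and its output is distributed as the ideal output conditioned on an event of probability $1-\delta$. The ideal output has law $\mu_\Phi$. Hence the sampler always returns a solution, and its law is within total variation distance $\delta$ of $\mu_\Phi$.

The expected number of attempts is $1/(1-\delta)\le2$. Wald's identity, Lemma~\ref{lem:cost}, and $\lambda\le1+\alpha$ give the running time.
\end{proof}

\end{document}
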